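\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rb}{\overline{r}}
\newcommand{\rhob}{\overline{\rho}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\GE}{GE}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
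\DeclareMathOperator{\ad}{ad}

\title{Galois representations of conductor one and exceptional groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A \(p\)-adic representation of \(\Gal(\overline\Q/\Q)\) has conductor one if it is unramified outside \(p\) and crystalline at \(p\).
We construct infinitely many potentially automorphic compatible systems of dimension \(56\) and conductor one with monodromy of type \(E_7\).
The key step is to find an irreducible residual representation of type \(E_7\) which is ramified only at its own characteristic.
We obtain it from a Hilbert modular form over a field of degree seven ramified only at \(313\).
We also determine, for every \(p\ge11\), the adjoint simple groups which are monodromy groups of odd \(p\)-adic representations of conductor one.
They are the groups whose Weyl group contains \(-1\); in particular, \(E_8\) occurs.
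\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let \(G\) be a linear algebraic group over \(\overline\Q_p\).
We say that a continuous homomorphism \(\rho:\Gal_\Q\to G(\overline\Q_p)\) has \emph{conductor one} if it is unramified at every prime different from \(p\) and crystalline at \(p\).
This is the condition satisfied by the realizations of a motive with everywhere good reduction.
The Zariski closure of the image of \(\rho\) is its \emph{monodromy group}.
Serre \cite{SerreMotives} asked whether exceptional groups occur as motivic Galois groups.
This paper concerns the corresponding question for Galois representations and compatible systems when no bad prime is allowed.

With ramification permitted, much is known.
Dettweiler--Reiter \cite{DR} constructed motives of type \(G_2\), and Yun \cite{Yun} treated \(G_2\), \(E_7\) and \(E_8\).
Patrikis \cite{Patrikis} obtained geometric representations with exceptional monodromy by deforming the composition of a two-dimensional representation with a principal \(\SL_2\).
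His method, and its extension by Fakhruddin--Khare--Patrikis \cite{FKP}, introduces auxiliary ramified primes.
Boxer--Calegari--Emerton--Levin--Madapusi Pera--Patrikis \cite{E6} constructed compatible systems of type \(E_6\) over CM fields by applying potential automorphy to the minuscule representation.

The case of conductor one was studied from the automorphic side by Chenevier and Renard \cite{CR}, who considered which groups arise as Sato--Tate groups of algebraic cusp forms of level one.
They treated classical groups of small rank and gave conjectural counts for \(G_2\).
Shan \cite{Shan} gave conjectural counts for \(F_4\).
We know of no earlier example of conductor one for \(E_7\) or \(E_8\).

Write \(E_7\) for the simply connected group, embedded in \(\GL_{56}\) by its minuscule representation, and put \(\GE_7=E_7\cdot\Gm\subset\GL_{56}\).
Compatible systems are understood as in \cite[\S~5.1]{BLGGT}.

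\begin{thm}[Main theorem]\label{thm:main}
There are infinitely many strictly pure compatible systems \((\rho_\lambda)_\lambda\) of \(56\)-dimensional representations of \(\Gal_\Q\), no two of which differ by a twist, with the following properties.
\begin{enumerate}
\item Every \(\rho_\lambda\) has conductor one.
\item The Hodge--Tate weights are distinct, and the system becomes cuspidal automorphic over a totally real Galois extension of \(\Q\).
\item The monodromy group of \(\rho_\lambda\) is \(\GE_7\) for a place \(\lambda\) above \(313\), and for all \(\lambda\) above a set of primes of positive density.
\end{enumerate}
\end{thm}

For a single prime \(p\) we can treat all simple groups.
Call \(\rho\) \emph{odd} if the dimension of the subspace fixed by complex conjugation in the derived Lie algebra of \(G\) equals the number of positive roots.

\begin{thm}\label{thm:all}
Let \(p\ge11\), and let \(G\) be an adjoint simple group over \(\overline\Q_p\).
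There is an odd representation \(\Gal_\Q\to G(\overline\Q_p)\) of conductor one with Zariski dense image if and only if the Weyl group of \(G\) contains \(-1\).
In that case there are infinitely many, up to conjugacy.
\end{thm}

We do not prove that the systems of Theorem~\ref{thm:main} are automorphic over \(\Q\) itself, or that (3) holds for every \(\lambda\).
The representations of types \(F_4\) and \(E_8\) in Theorem~\ref{thm:all} are not shown to belong to compatible systems.
These two groups have no faithful representation with distinct weights, so the potential automorphy theorems used here do not apply.

The proof of Theorem~\ref{thm:main} rests on the lifting method of Khare and Wintenberger \cite{KW}.
We combine it with a minuscule representation, as in \cite{E6}, and use it to remove the ramification at the residual characteristic, as Boxer--Calegari--Gee \cite{BCG} did for classical groups.
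The method requires an odd representation \(\rhob:\Gal_\Q\to\GE_7(\overline\F_p)\) which is unramified outside \(p\) and is irreducible in dimension \(56\), even over \(\Q(\zeta_p)\).
Finding \(\rhob\) is the main difficulty.
No proper connected subgroup of \(E_7\) in characteristic zero is irreducible in dimension \(56\).
Induction from an abelian field is also of no use, since an abelian field of degree prime to \(p\) which is unramified outside \(p\) lies in \(\Q(\zeta_p)\).

We use the subgroup of type \(A_1^7\), together with a non-abelian group of order \(21\) permuting its factors.
There is a septic field \(k\) with this Galois group which is ramified only at \(p=313\), and a Hilbert modular form over \(k\) then gives a candidate for \(\rhob\).
The field \(k\) has three primes above \(p\).
We impose at one of them a local condition different from that at the other two.
Together with a unit of \(k\), this forces the required irreducibility, and no Hecke eigenvalue has to be computed.
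Theorem~\ref{thm:all} is proved separately.
It uses the principal \(\SL_2\), as in \cite{Patrikis}, but replaces the auxiliary primes by the vanishing of Selmer groups due to Newton and Thorne \cite{NTSelmer}.

Section~\ref{sec:group} contains the group theory.
In Section~\ref{sec:residual} we construct \(\rhob\), and in Section~\ref{sec:local} we find crystalline lifts of its restriction at \(p\).
Theorems~\ref{thm:main} and~\ref{thm:all} are proved in Sections~\ref{sec:main} and~\ref{sec:all}.
Section~\ref{sec:data} gives the numerical data for \(k\).

\section*{Notation}

We write \(\Gal_K\) for the absolute Galois group of a field \(K\), and put \(\Gamma=\Gal_{\Q_p}\).
Let \(\eps\) be the \(p\)-adic cyclotomic character, \(\omega\) its reduction, and \(\langle\eps\rangle\) its pro-\(p\) part.
The Hodge--Tate weight of \(\eps\) is \(1\).
We denote by \(E\) a finite extension of \(\Q_p\), with ring of integers \(\calO\) and residue field \(\F\), and enlarge it when necessary.
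Irreducibility always means absolute irreducibility.
For polarized representations, the relation \(\sim\) between local lifts, and potential diagonalizability, we follow \cite[\S\S~1.4, 2.1]{BLGGT}.

\section{The group \(E_7\)}\label{sec:group}

\subsection{The subgroup of type \(A_1^7\)}

Let \(V\) be the minuscule representation of the split group \(E_7\) over \(\calO\), with \(p>7\).
It is symplectic, and its \(56\) weights are distinct and form one orbit under the Weyl group.
Let \(\nu:\GE_7\to\Gm\) be the similitude character.

Seven mutually orthogonal roots \(\beta_i\) define a homomorphism \(\SL_2^7\to E_7\).
Their indices are the points of a Fano plane, and the stabilizer of \(\{\beta_i\}\) in the Weyl group is the automorphism group \(\GL_3(\F_2)\) of this plane.
If \(W_i\) is the standard representation of the \(i\)-th factor, then
\begin{equation}\label{eq:branch}
V=\bigoplus_L\ \bigotimes_{i\in L}W_i,
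\qquad
\Lie E_7=\bigoplus_i\mathfrak{sl}(W_i)\oplus\bigoplus_L\ \bigotimes_{i\notin L}W_i,
\end{equation}
where \(L\) runs over the seven lines; see, for example, \cite{Manivel}.

Put
\[
\Phi=\{x\mapsto ax+b\mid a\in\{1,2,4\},\ b\in\F_7\}.
\]
There are two \(\Phi\)-stable Fano planes on \(\F_7\).
Their lines are the translates of \(\{1,2,4\}\) and of \(\{3,5,6\}\), respectively.
We identify our plane with one of them; the choice will be made in Proposition~\ref{prop:irred}.

Fix root vectors for the \(\beta_i\).
The elements of the normalizer of the maximal torus which permute these vectors form an extension of \(\GL_3(\F_2)\) by the finite \(2\)-group \(\bigcap_i\ker\beta_i\).
Since \(\Phi\) has odd order, this extension splits over \(\Phi\).
We thus regard \(\Phi\) as a subgroup of \(E_7(\calO)\), acting on \(\SL_2^7\) by permutation.
Put
\[
H=\{(g_i)\in\GL_2^7\mid \det g_i\text{ is independent of }i\}.
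\]
The first decomposition in \eqref{eq:branch} gives a homomorphism
\begin{equation}\label{eq:embedding}
H\rtimes\Phi\longrightarrow\GE_7,
\end{equation}
and \(\nu\) pulls back to the cube of the common determinant.

\subsection{Monodromy groups}

We use the following consequence of Dynkin's classification \cite{Dynkin}: in characteristic zero, no proper closed connected subgroup of \(E_7\) acts irreducibly on \(V\).

\begin{lem}\label{lem:connected}
The monodromy group of a representation of conductor one is connected.
\end{lem}

\begin{proof}
A faithful representation of the component group gives a Galois representation of conductor one with finite image.
A crystalline representation with finite image is unramified.
The component group is therefore the Galois group of an extension of \(\Q\) unramified at all primes, and is trivial by Minkowski's theorem.
\end{proof}

\begin{lem}\label{lem:torus}
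Let \(M\subset\GL(V)\) be a connected reductive group over an algebraically closed field of characteristic zero.
Assume that \(M\) is irreducible on \(V\) and shares a maximal torus with \(\GE_7\).
Then \(M\) is conjugate to \(\GE_7\).
\end{lem}

\begin{proof}
The Weyl group of \(M\) permutes the \(56\) weights linearly, so it is a reflection subgroup of \(W(E_7)\).
Every weight is a vertex of the convex hull of the weights.
By irreducibility, this subgroup is therefore transitive on them.
The corresponding subsystem subgroup of \(E_7\) is then irreducible on \(V\), and equals \(E_7\).
Thus \(M\) has type \(E_7\).
Its center contains the scalars, and \(V\) is its minuscule representation.
\end{proof}

\section{The residual representation}\label{sec:residual}

In Sections~\ref{sec:residual}--\ref{sec:main} we take \(p=313\), so that \(p-1=24\cdot13\).

\subsection{Hilbert modular forms over a septic field}

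Let \(k\) be the field of Section~\ref{sec:data}.
It is totally real of degree seven and unramified outside \(p\), and its Galois closure \(\widetilde k\) has group \(\Phi\).
An inertia group at \(p\) is cyclic, and its conjugates generate \(\Phi\).
Hence it has order three.
It is its own normalizer, so it is also the decomposition group.
Therefore
\[
p\,\calO_k=\fp_1\fp_2^3\fp_3^3,\qquad k_{\fp_1}=\Q_p.
\]
The cubic subfield of \(\widetilde k\) lies in \(\Q(\zeta_p)\).
It follows that \(k_{\fp_2}\) and \(k_{\fp_3}\) are both the cubic subfield of \(\Q_p(\zeta_p)\), and that \(\omega\) has order \(104\) on their inertia groups.
By Lemma~\ref{lem:unit}, there is a unit \(u\) of \(k\) such that \(u^{24}\) has order \(13\) modulo \(\fp_1\).

\begin{lem}\label{lem:hilbert}
Let \(\kappa\) be a positive multiple of \(24\).
There is a representation \(r:\Gal_k\to\GL_2(\calO)\), unramified outside \(p\) and with determinant \(\eps\), satisfying the following conditions.
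\begin{enumerate}
\item At \(\fp_1\), it is crystalline with Hodge--Tate weights \(\kappa/2\) and \(1-\kappa/2\).
\item At \(\fp_j\), for \(j=2,3\), it has the form
\(\eta_j\otimes\left(\begin{smallmatrix}\eps&*\\0&1\end{smallmatrix}\right)\),
where \(\eta_j\) is unramified and \(\eta_j^2=1\).
\end{enumerate}
\end{lem}

\begin{proof}
Fix \(\overline\Q_p\simeq\mathbb C\), and let \(v_1\) be the real place of \(k\) corresponding to \(\fp_1\).
Let \(B\) be the quaternion algebra over \(k\) ramified at \(\fp_2\), \(\fp_3\), and the six real places other than \(v_1\).
A maximal order defines an open compact subgroup of the finite adelic points of \(B^\times/\Gm\), and hence a cocompact Fuchsian group.
If this group has an element of order \(e>1\), then \(\cos(2\pi/e)\in k\).
The only abelian subfield of \(k\) is \(\Q\), so \(e\in\{2,3,4,6\}\).

Let \((g;e_1,\ldots,e_t)\) be its signature, and put \(A=2g-2+\sum(1-1/e_i)>0\).
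Since every \(e_i\) divides \(\kappa/2\), the Riemann--Roch theorem shows that the space of holomorphic forms of weight \(\kappa\) has dimension \(\kappa A/2-(g-1)\).
This is positive, as \(A>0\) and \(A\ge2g-2\).

The Jacquet--Langlands correspondence now gives a Hilbert cusp form with trivial central character, of weight \(\kappa\) at \(v_1\) and weight \(2\) at the other real places.
It is an unramified twist of the Steinberg representation at \(\fp_2\) and \(\fp_3\), and is unramified elsewhere.
Its Galois representation, twisted to have determinant \(\eps\), has the stated properties by local--global compatibility \cite{Saito}.
For (2), we use that a two-dimensional semistable, non-crystalline representation with all labelled weights \(\{0,1\}\) is an unramified twist of an extension of \(1\) by \(\eps\).
\end{proof}

\begin{lem}\label{lem:rbar}
For some \(\kappa\in\{24,48,72,96,120\}\), the reduction \(\rb\) of \(r\) is irreducible.
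\end{lem}

\begin{proof}
Suppose that \(\rb\) is reducible.
By Fontaine--Laffaille theory, one of its two constituents, say \(\theta\), equals \(\omega^{\kappa/2}\) on inertia at \(\fp_1\).
For \(j=2,3\), it equals \(\omega^{e_j}\) on inertia at \(\fp_j\), with \(e_j\in\{0,1\}\).
It is unramified at the other finite places.
Let \(u_j\in\F_p^\times\) be the reduction of \(N_{k_{\fp_j}/\Q_p}(u)\).
The reciprocity law for the totally positive unit \(u^2\) gives
\[
u_1^{\kappa}=u_2^{-2e_2}u_3^{-2e_3}.
\]
The right side takes at most four values, independent of \(\kappa\).
The left side takes five distinct values, since \(u_1^{24}\) has order \(13\).
\end{proof}

We fix such a \(\kappa\).

\subsection{Construction and irreducibility}

Identify \(\Gal_\Q/\Gal_k\) with the \(\Phi\)-set \(\F_7\), and choose representatives \(t_i\).
Put \(d(\gamma)=\mathrm{diag}(\omega(\gamma),1)\) and
\begin{equation}\label{eq:induction}
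g_i(\gamma)=d(t_{\gamma i})\,\rb(t_{\gamma i}^{-1}\gamma t_i)\,d(t_i)^{-1}
\qquad(\gamma\in\Gal_\Q).
\end{equation}
We view \(g_i(\gamma)\) as a map \(W_i\to W_{\gamma i}\).
Its determinant is \(\omega(\gamma)\), so these maps define a homomorphism \(\Gal_\Q\to H(\F)\rtimes\Phi\).
Changing the \(t_i\), or replacing \(d\) by another matrix-valued function with determinant \(\omega\), conjugates it by an element of \(\SL_2^7(\F)\).
Composing with \eqref{eq:embedding}, we obtain
\[
\rhob:\Gal_\Q\longrightarrow\GE_7(\F).
\]
It is unramified outside \(p\), and \(\nu\circ\rhob=\omega^3\).
Complex conjugation fixes each index and has eigenvalues \(1,-1\) on each \(W_i\).
By \eqref{eq:branch}, its fixed space in \(\Lie E_7\) has dimension \(7+7\cdot8=63\).
Thus \(\rhob\) is odd.

\begin{prop}\label{prop:irred}
For at least one of the two Fano planes, the restriction of \(\rhob\) to \(\Gal_{\Q(\zeta_p)}\) is irreducible on \(V\).
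\end{prop}

\begin{proof}
Write \(\rb_i\) for the representation of \(\Gal_{\widetilde k}\) on \(W_i\).
The group \(\Gal_{\Q(\zeta_p)}\) maps onto the translations in \(\Phi\), and so permutes the seven summands \(V_L=\bigotimes_{i\in L}W_i\) transitively.
It suffices to show that the \(V_L\) are irreducible and pairwise non-isomorphic under \(\Gal_{\widetilde k(\zeta_p)}\).

The projective image of inertia at \(\fp_2\) under \(\rb\) contains an element of order \(104\).
By Lemma~\ref{lem:rbar} and Dickson's classification, the projective image of \(\rb\) is either dihedral of order prime to \(p\), or conjugate to \(\PSL_2(\F_q)\) or \(\PGL_2(\F_q)\) for a power \(q\) of \(p\).

Suppose first that it is not dihedral.
Let \(P\subset\PGL_2(\F_q)^7\) be the image of \(\Gal_{\widetilde k}\) under the projectivizations of the \(\rb_i\).
Its commutator subgroup \(P'\) maps onto each factor \(\PSL_2(\F_q)\).
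If \(P'\) does not map onto the product of the factors with indices \(i\ne j\), then its image there is the graph of an automorphism, by Goursat's lemma.
Since \(P\) normalizes this graph, \(\ad^0\rb_i\) is a Frobenius twist of \(\ad^0\rb_j\).

Consider the prime of \(\widetilde k\) above \(p\) whose decomposition group fixes \(i\).
On its inertia group, \(\omega\) has order \(104\), and \(\ad^0\rb_j\) has constituents \(1,\omega^{\pm1}\), which are fixed by Frobenius twisting.
By Fontaine--Laffaille theory, \(\ad^0\rb_i\) has constituents \(1,\psi^{\pm1}\), where either \(\psi=\omega^{\kappa-1}\) or \(\psi^{p+1}=1\).
As \(104\) divides none of \(\kappa\), \(\kappa-2\) and \(p+1\), we have a contradiction.
Hence \(P'\) maps onto every pair of factors, and \(P'=\PSL_2(\F_q)^7\) by \cite[Lemma~5.2.2]{Ribet}.
The image of \(\Gal_{\widetilde k(\zeta_p)}\) contains \(P'\).
So each \(V_L\) is irreducible, and the inverse image of the \(i\)-th factor acts on it by scalars exactly when \(i\notin L\).
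This proves the assertion for either plane.

Suppose now that the projective image is dihedral.
Then \(\rb\) is induced from the kernel of a quadratic character \(\xi\) of \(\Gal_k\), unramified outside \(p\).
The projective image of inertia at \(\fp_2\) is cyclic of order greater than two, so \(\xi\) is unramified at \(\fp_2\).
Let \(\xi_i\) be the corresponding characters of \(\Gal_{\widetilde k}\), and put
\[
I=\Bigl\{\sum_i c_iX^i\ \Bigm|\ \prod_i\xi_i^{c_i}=1\text{ on }\Gal_{\widetilde k(\zeta_p)}\Bigr\}
\subset\F_2[X]/(X^7-1).
\]
This is an ideal.
We claim that \(1+X\notin I\).
Otherwise \(\xi_{i+1}=\xi_i\xi'\) for all \(i\), where \(\xi'\) is a fixed power of \(\omega\) of order at most two.
Since seven is odd, \(\xi'=1\).
The common character \(\xi_i\) then cuts out a Galois extension of \(\Q\) whose group is a central extension of \(\Phi\) by \(\Z/2\).
This extension of groups splits, so the field is \(\widetilde k(\sqrt p)\).
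This contradicts the fact that \(\xi\) is unramified at \(\fp_2\).

It follows that all elements of \(I\) vanish at some primitive seventh root of unity \(z\in\F_8\).
In particular, \(I\) contains no sum of one or two distinct monomials.
Moreover,
\[
(z+z^2+z^4)+(z^3+z^5+z^6)=1.
\]
We choose the plane for which the corresponding sum is non-zero.
Then, for every line \(L\), the three characters \(\xi_i\) with \(i\in L\) are independent on \(\Gal_{\widetilde k(\zeta_p)}\).

Put \(\Delta_0=\bigcap_i\ker\xi_i\) and \(\Delta=\Delta_0\cap\ker\omega\).
On \(\Delta_0\), the representation \(\rb_i\) is a sum of two characters; let \(\chi_i\) be their ratio.
This decomposes each \(V_L\) into eight \(\Delta\)-stable lines, which \(\Gal_{\widetilde k(\zeta_p)}\) permutes transitively.
It remains to see that the \(56\) resulting characters of \(\Delta\) are distinct.
Their squares are the products \(\prod_{i\in L}\chi_i^{\pm1}\).
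A coincidence would therefore make \(\prod_i\chi_i^{n_i}\) a power of \(\omega\) on \(\Delta_0\), with \(|n_i|\le2\) and some \(n_i\ne0\).

The elementary abelian \(2\)-group \(\Gal_{\widetilde k}/\Delta_0\) acts on the characters of \(\Delta_0\) of \(13\)-power order.
The \(13\)-part of \(\chi_i\) is non-trivial, since \(13\mid104\), and lies in the \(\xi_i\)-eigenspace.
The \(13\)-part of \(\omega\) is invariant.
The \(\xi_i\) are distinct and non-trivial, so the relation forces all \(n_i\) to vanish.
This contradiction completes the proof.
\end{proof}

\section{Crystalline lifts}\label{sec:local}

\subsection{Two local lemmas}

\begin{lem}\label{lem:gap}
Let \(X\) be a \(p\)-adic representation of \(\Gamma\) with a finite stable filtration whose graded pieces are crystalline.
Assume that the Hodge--Tate weights of each step exceed those of the quotient by that step by at least two.
Then \(X\) is crystalline.
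\end{lem}

\begin{proof}
Let \(Y\) be crystalline with all weights at least two.
Then \(H^0(\Gamma,Y)=H^2(\Gamma,Y)=0\).
The local Euler characteristic formula and \cite[Corollary~3.8.4]{BK} show that both \(H^1(\Gamma,Y)\) and \(H^1_f(\Gamma,Y)\) have dimension \(\dim Y\).
Hence they coincide.
Apply this to the successive extensions forming \(X\).
\end{proof}

\begin{lem}\label{lem:perturb}
Let \(P=U\rtimes M\) be an algebraic group over \(E\), with \(U\) unipotent.
Let \(\sigma:\Gamma\to P(E)\) be a continuous homomorphism, with projection \(\sigma_M\) to \(M(E)\).
Assume that \(\eps\) is not a constituent of \(\Lie U\) under \(\sigma_M\).
If continuous homomorphisms \(\sigma_{M,n}:\Gamma\to M(E)\) converge uniformly to \(\sigma_M\), then for large \(n\) they lift to continuous homomorphisms \(\sigma_n:\Gamma\to P(E)\) which converge uniformly to \(\sigma\).
\end{lem}

\begin{proof}
We lift successively along the descending central series of \(U\).
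At each step the kernel is a vector group \(A\), on which \(P\) acts through \(M\).
Choose a lattice \(A^\circ\) stable under \(\sigma_M\).
For large \(n\) it is stable under \(\sigma_{M,n}\); denote this module by \(A_n^\circ\).
By local duality, \(H^2(\Gamma,A^\circ)\) is killed by some \(p^N\).
For large \(n\), we have \(A_n^\circ/p^{N+1}=A^\circ/p^{N+1}\) as \(\Gamma\)-modules.
Since \(\Gamma\) has cohomological dimension two, Nakayama's lemma shows that \(p^N\) also kills \(H^2(\Gamma,A_n^\circ)\).

Using a section of varieties, lift the homomorphisms of the previous step to continuous maps converging to the corresponding projection of \(\sigma\).
Their failure to be homomorphisms is measured by \(2\)-cocycles with values in \(p^{m_n}A_n^\circ\), where \(m_n\to\infty\).
These are coboundaries of cochains with values in \(p^{m_n-N}A_n^\circ\).
Correcting by these cochains gives the required lifts.
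\end{proof}

\subsection{Lifts with distinct Hodge--Tate weights}

\begin{prop}\label{prop:local}
The restriction \(\rhob|_\Gamma\) has a lift \(\rho_p:\Gamma\to\GE_7(\calO)\) which is crystalline and potentially diagonalizable on \(V\), has \(56\) distinct Hodge--Tate weights, and satisfies \(\nu\circ\rho_p=\eps^w\) for an odd integer \(w\).
The difference between its largest and smallest weights can be made arbitrarily large.
\end{prop}

\begin{proof}
We first construct a lift inside \(H\rtimes\Phi\), and then perturb it inside \(\GE_7\).
We may assume that \(\Gamma\) fixes the index \(0\).
Its other orbits are \(O_2=\{1,2,4\}\) and \(O_3=\{3,5,6\}\), corresponding to \(\fp_2\) and \(\fp_3\).
Let \(s:\Gamma\to\Phi\) be the permutation action, whose image has order three.

For \(j=2,3\), the restriction of \(\rb\) at \(\fp_j\) defines a class \(c_j\in H^1(k_{\fp_j},\F(\omega))\).
Since \(H^1(\Gamma,\F)\) has dimension two, it contains a non-zero class \(a_j\) whose restriction has zero cup product with \(c_j\).
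This restriction is non-zero, as \([k_{\fp_j}:\Q_p]=3\).
After scaling \(a_j\), we can choose a character
\[
\delta_j:\Gamma\to1+pW(\F),\qquad \delta_j\equiv1+pa_j\pmod{p^2},
\]
whose restriction to inertia is either \(1\) or \(\langle\eps\rangle\).
Local duality gives \(H^2(k_{\fp_j},W(\F)(\eps\delta_j^2))\simeq\F\).
By Kummer theory \(c_j\) lifts to \(W(\F)(\eps)\), so the obstruction to lifting it to \(W(\F)(\eps\delta_j^2)\) is \(2a_j\cup c_j=0\).
Thus \(\rb\) has an upper triangular lift \(r_j\) at \(\fp_j\) with diagonal
\[
d_j=\eta_j\otimes\mathrm{diag}(\eps\delta_j,\delta_j^{-1}).
\]
Note that \(d_j\) extends to \(\Gamma\).
Let \(r_1\) be the restriction of \(r\) at \(\fp_1\).

Use \(r_1\) at the index \(0\), and apply \eqref{eq:induction} on \(O_j\) with \(r_j\) and \(d_j\) in place of \(\rb\) and \(d\).
After conjugation, we obtain a lift \(\sigma\) of \(\rhob|_\Gamma\) of the form
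\[
\sigma(\gamma)=v(\gamma)\,\sigma_c(\gamma)\,\tau(\gamma).
\]
Here \(v(\gamma)\) is upper unipotent in the factors \(i\ne0\) and trivial in the factor \(0\), and
\[
\sigma_c=\bigl(r_1,\mathrm{diag}(\eps,1),\ldots,\mathrm{diag}(\eps,1)\bigr),
\qquad
\tau=\lambda_2(\eta_2\delta_2)\,\lambda_3(\eta_3\delta_3)\,s,
\]
where the cocharacter \(\lambda_j(t)\) is \(\mathrm{diag}(t,t^{-1})\) on the factors in \(O_j\) and trivial on the others.

Let \(\SL_2^{(0)}\) be the factor with index \(0\).
Its centralizer in \(\GE_7\) is the connected group \(Z=\Spin_{12}\cdot\Gm\).
The image of \(s\) is generated by a semisimple element of \(Z\) which centralizes \(\lambda_2\) and \(\lambda_3\).
Centralizers of tori in \(Z\) are connected, so some maximal torus \(S\) of \(Z\) contains the images of \(s\), \(\lambda_2\) and \(\lambda_3\).
Put \(M=\SL_2^{(0)}\cdot S\).
Let \(U\) be the unipotent radical of the parabolic subgroup of \(Z\) defined by \(\lambda_2\lambda_3\).
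Then \(\sigma\) takes values in \(U\rtimes M\), and \(\sigma_M=\sigma_c\tau\).

Each line through \(0\) meets each of \(O_2\) and \(O_3\) in one point.
By \eqref{eq:branch}, the weights of \((\lambda_2,\lambda_3)\) on \(\Lie U\) are therefore \((2,0)\), \((0,2)\) and \((2,2)\).
Hence the constituents of \(\Lie U\) have the form
\[
\eps\delta_2^2\psi,\qquad\eps\delta_3^2\psi,\qquad\eps^2\delta_2^2\delta_3^2\psi
\qquad(\psi^3=1).
\]
The first two differ from \(\eps\) because \(\delta_j\) has infinite order.
The third differs from \(\eps\) already after reduction.
So Lemma~\ref{lem:perturb} applies.

Regard \(\tau\) as a homomorphism \(\Q_p^\times\to S(E)\).
For \(\mu\in X_*(S)\), let \(\tau_\mu\) agree with \(\tau\) at \(p\) and with \(\mu\circ\eps\) on inertia.
On inertia we have \(\tau=\mu_1(\eps/\langle\eps\rangle)\,\mu_2(\langle\eps\rangle)\) for some \(\mu_1,\mu_2\in X_*(S)\).
Thus \(\tau_\mu\) is as close to \(\tau\) as we wish, provided that
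\begin{equation}\label{eq:mu}
\mu\equiv\mu_1\pmod{p-1},\qquad\mu\equiv\mu_2\pmod{p^N}
\end{equation}
with \(N\) large.
Subject to \eqref{eq:mu}, choose \(\mu\) positive on the roots of \(U\), and such that its values on distinct weights of \(S\) in \(V\) are very far apart.
By Lemma~\ref{lem:perturb}, the homomorphism \(\sigma_c\tau_\mu\) lifts to \(\rho_p:\Gamma\to(U\rtimes M)(E)\) close to \(\sigma\).
In particular, \(\rho_p\) takes values in \(\GE_7(\calO)\) and lifts \(\rhob|_\Gamma\).

Filter \(V\) by the subspaces on which \(\mu\) has weights at least a given integer.
This filtration is \(\rho_p\)-stable, and its non-zero graded pieces are the weight spaces of \(S\).
Since the weights of \(\GE_7\) on \(V\) are distinct, each such space is either the trivial or the standard representation of \(\SL_2^{(0)}\).
So \(\Gamma\) acts on it by a crystalline character, or by a twist of \(r_1\) by such a character.
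The Hodge--Tate weights are distinct, and \(\rho_p\) is crystalline by Lemma~\ref{lem:gap}.

The representation \(r_1\) is potentially diagonalizable, being in the Fontaine--Laffaille range.
A crystalline representation having a filtration with potentially diagonalizable graded pieces is potentially diagonalizable; for both facts see \cite[\S~1.4]{BLGGT}.
Finally, \(\nu\circ\rho_p\) is a crystalline lift of \(\omega^3\).
After an unramified scalar twist with trivial reduction, it equals \(\eps^w\), with \(w\equiv3\pmod{p-1}\).
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

\subsection{A global lift}

Fix \(\rho_p\) as in Proposition~\ref{prop:local}.
Let \(\mathcal C\) be the irreducible component containing \(\rho_p\) in the space of crystalline \(\GE_7\)-valued lifts of \(\rhob|_\Gamma\) with the same Hodge type and similitude character.
Let \(R\) be the universal ring for \(\GE_7\)-valued deformations of \(\rhob\) which are unramified outside \(p\), have similitude character \(\eps^w\), and lie on \(\mathcal C\) at \(p\).

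\begin{prop}\label{prop:global}
The ring \(R\) has a \(\overline\Q_p\)-valued point.
\end{prop}

\begin{proof}
We show that \(R\) has dimension at least one and is finite over \(\calO\).

Since \(p\nmid56\), Proposition~\ref{prop:irred} shows that \(\Lie E_7\) has no non-zero invariants under \(\Gal_{\Q(\zeta_p)}\).
The trace form of \(V\) is non-degenerate on \(\Lie E_7\) in characteristic \(p\).
So this module is self-dual, and is a direct summand of \(\mathrm{End}(V)\).
Bellovin--Gee \cite[Theorem~B and \S~4.2]{BG} prove that a deformation ring such as \(R\) has dimension at least one, provided that the residual representation is odd, the Hodge type is regular, and the Tate twist of the dual of the derived Lie algebra has no non-zero Galois invariants.
All these conditions hold here.

Put \(F=\Q(\zeta_{12})\).
It is unramified over \(\Q(\sqrt3)\) at all finite places, and \(p\) splits completely in it.
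Since it is ramified only at \(2\) and \(3\), it is linearly disjoint from the field cut out by \(\rhob\oplus\omega\).
Thus \(\rhob|_{\Gal_F}\) is a totally odd polarized representation, irreducible over \(F(\zeta_p)\).
As \(p\ge2(56+1)\), its image over \(F(\zeta_p)\) is adequate.
We now apply three results.
\begin{enumerate}
\item By \cite[Theorem~4.3.1]{BLGGT}, there is a polarized \(\GL_{56}\)-valued lift \(\rho'\) of \(\rhob|_{\Gal_F}\), with multiplier \(\eps^w\) and unramified outside \(p\), such that \(\rho'\sim\rho_p\) at the places above \(p\).
This uses the potential diagonalizability of \(\rho_p\) and the distinctness of its weights.
\item By \cite[Theorem~4.5.1]{BLGGT}, the lift \(\rho'\) is automorphic over a CM extension \(F'/F\) such that \(\rhob\) remains irreducible over \(F'(\zeta_p)\).
\item Let \(R'\) be the universal ring for polarized deformations of \(\rhob|_{\Gal_{F'}}\) with multiplier \(\eps^w\) which are unramified outside \(p\) and lie on the same crystalline components as \(\rho'\) above \(p\).
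Since it has an automorphic point, \(R'\) is finite over \(\calO\) by \cite[Theorem~10.1]{Thorne}.
\end{enumerate}
A point in characteristic zero lies on a unique crystalline component.
Restriction to a place of \(F'\) above \(p\) therefore maps \(\mathcal C\) into the component containing \(\rho'\), and we obtain a homomorphism \(R'\to R\).

Because \(\Lie E_7\) is a direct summand of \(\mathrm{End}(V)\), the map from \(\GE_7\)-valued to \(\GL_{56}\)-valued deformations of \(\rhob\) is injective on tangent spaces.
By Carayol's lemma, \(R\) is therefore topologically generated by traces on \(V\).
Let \(\mathfrak m'\) be the maximal ideal of \(R'\), and let \(\mathfrak q\) be a prime ideal of \(R\) containing \(\mathfrak m'R\).
The universal representation modulo \(\mathfrak q\) is the trivial deformation on \(\Gal_{F'}\), so it has finite image.
Its traces are finitely many elements algebraic over \(\F\), and \(R/\mathfrak q\) is finite.
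Hence \(R/\mathfrak m'R\) is Artinian, and \(R\) is finite over \(R'\) by Nakayama's lemma.
\end{proof}

\subsection{The compatible system}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let \(\rho:\Gal_\Q\to\GE_7(\overline\Q_p)\) be given by Proposition~\ref{prop:global}.
It has conductor one and is irreducible on \(V\).
Its monodromy group is connected by Lemma~\ref{lem:connected}, and so its derived group is \(E_7\) by Dynkin's theorem.
Since \(\eps^w\) has infinite order, the monodromy group is \(\GE_7\).

The representation \(\rho\) is totally odd and polarized, has distinct Hodge--Tate weights, is potentially diagonalizable at \(p\), and is residually irreducible over \(\Q(\zeta_p)\).
As \(p\ge2(56+1)\), it is cuspidal automorphic over a totally real Galois field \(K\), and belongs to a strictly pure compatible system \((\rho_\lambda)_\lambda\) \cite[Corollary~4.5.2 and Theorem~5.5.1]{BLGGT}.
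This proves (2).

Let \(\ell\) be any prime, and let \(K'\subset K\) be the decomposition field of a place above \(\ell\).
Then \(K/K'\) is solvable, and \(K'\) has a place \(v\) with \(K'_v=\Q_\ell\).
By solvable descent, \(\rho|_{\Gal_{K'}}\) is attached to a cuspidal representation \(\pi\).
By the Chebotarev density theorem, every \(\rho_\lambda|_{\Gal_{K'}}\) is attached to \(\pi\).
Local--global compatibility holds at \(v\) for all \(\lambda\), including those above \(\ell\) \cite{Car1,Car2}.
Applied to \(\rho\), it shows that \(\pi_v\) is unramified.
Applied to \(\rho_\lambda\), it then shows that \(\rho_\lambda\) is unramified at \(\ell\) if \(\lambda\nmid\ell\), and crystalline at \(\ell\) if \(\lambda\mid\ell\).
This proves (1).

In particular, all the monodromy groups are connected.
Their maximal tori are independent of \(\lambda\), up to conjugacy in \(\GL_{56}\) \cite{SerreLetter}.
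By the theorem of Patrikis and Taylor \cite{PT}, applied over \(K\), the representation \(\rho_\lambda\) is irreducible for all \(\lambda\) above a set of primes of positive density.
Lemma~\ref{lem:torus} now gives (3).

Finally, the difference between the extreme Hodge--Tate weights is unchanged by twisting, and is unbounded as \(\rho_p\) varies.
We therefore obtain infinitely many systems up to twist.
\end{proof}

\section{Arbitrary simple groups}\label{sec:all}

\subsection{The principal representation}

Let \(p\ge11\), and let \(G\) be an adjoint simple group.
Fix a Borel subgroup \(B=TN\), and write \(\fg,\fb,\fn\) for the Lie algebras of \(G,B,N\).
An involution of \(\fg\) whose fixed space has dimension \(\dim\fn\) is a Chevalley involution.
It is inner exactly when the Weyl group contains \(-1\).
This proves the necessity in Theorem~\ref{thm:all}.
Assume from now on that the Weyl group contains \(-1\).
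Equivalently, all exponents \(m\) of \(G\) are odd.

There is a \(p\)-ordinary cuspidal eigenform \(f\) of level one.
For \(p=11,13\), take Ramanujan's \(\Delta\).
For \(p\ge17\), the curve \(X_0(p)\) has positive genus.
A newform of weight two and level \(p\) has \(a_p=\pm1\), and is congruent to a cuspidal eigenform of level one and weight \(p+1\) \cite{SerrePadic}.
Let \(h\ge12\) be the weight of \(f\).

Let \(\mathcal G\) be the Galois group of the maximal extension of \(\Q\) unramified outside \(p\) and \(\infty\).
Compose the projectivization of \(\rho_f\) with a principal homomorphism \(\PGL_2\to G\), and call the result \(\rho_0:\mathcal G\to G(E)\).
Then
\[
\fg=\bigoplus_m\Sym^{2m}\rho_f\otimes(\det\rho_f)^{-m}.
\]
Complex conjugation fixes a subspace of dimension \(m\) in the \(m\)-th summand, so \(\rho_0\) is odd.
By ordinarity, we may assume that \(\rho_0(\Gamma)\subset B(E)\), and that a root of height \(a\) has Hodge--Tate weight \((h-1)a\).

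\begin{lem}\label{lem:selmer}
We have \(H^2(\mathcal G,\fg)=0\), \(H^2(\Gamma,\fn)=0\), and
\[
H^1(\Gamma,\fg)=H^1(\mathcal G,\fg)\oplus H^1_f(\Gamma,\fb).
\]
\end{lem}

\begin{proof}
The symmetric powers of \(f\) are cuspidal automorphic \cite{NTSym}.
Newton and Thorne \cite[Theorem~A]{NTSelmer} prove that the adjoint Bloch--Kato Selmer group of a regular algebraic cuspidal representation of unitary type vanishes if its Galois image over the \(p\)-power cyclotomic extension is enormous.
This applies to the symmetric powers of a form without complex multiplication, as shown there.
The adjoint representation of a large even symmetric power contains all the summands of \(\fg\), since the \(m\) are odd.
Hence \(H^1_f(\Q,\fg)=0\).

The weight \(1\) does not occur in \(\fg\), so \(H^2(\Gamma,\fg)=H^2(\Gamma,\fn)=0\).
We have \(\dim H^1_f(\Gamma,\fg)=\dim\fn+\dim H^0(\Gamma,\fg)\), and so \(H^1(\Gamma,\fg)/H^1_f(\Gamma,\fg)\) has dimension \(\dim\fb\).
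The group \(H^1(\mathcal G,\fg)\) injects into this quotient.
By oddness and the global Euler characteristic formula, it has dimension \(\dim\fb+\dim H^2(\mathcal G,\fg)\).
Thus \(H^2(\mathcal G,\fg)=0\), and the injection is bijective.
Finally, \(H^0(\Gamma,\fg/\fb)=0\).
Hence \(H^1_f(\Gamma,\fb)\) injects into \(H^1_f(\Gamma,\fg)\), and the two have the same dimension.
\end{proof}

\subsection{Variation of the weight}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
After conjugation and enlargement of \(E\), the image of \(\rho_0\) lies in \(G(\calO)\).
In the rigid generic fibre of the framed deformation ring of its reduction, let \(Y\) be the closed subspace defined by \(\rho(\Gamma)\subset B\).
The completed local ring of \(Y\) at \(\rho_0\) classifies the lifts of \(\rho_0\) to Artinian local \(E\)-algebras which satisfy this condition; see \cite[\S~2.3]{Kisin}.
Projection to \(T\) and restriction to inertia define a morphism from \(Y\) to the weight space \(\mathrm{Hom}(\Z_p^\times,T)\).

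We claim that this morphism is smooth at \(\rho_0\).
Let \(A'\to A\) be a surjection of Artinian local \(E\)-algebras with kernel \(E\).
Suppose that we are given a lift in \(Y(A)\), and a lift of its weight to \(A'\).
Since \(H^2(\mathcal G,\fg)=0\), the global representation lifts to \(A'\).
The \(T\)-valued character of \(\Q_p^\times\) lifts with the prescribed weight.
Since \(H^2(\Gamma,\fn)=0\), so does the \(B\)-valued representation of \(\Gamma\).
The global and local lifts differ by a class in \(H^1(\Gamma,\fg)\).
By Lemma~\ref{lem:selmer}, we can remove this class by modifying the global lift by \(H^1(\mathcal G,\fg)\) and the local lift by \(H^1_f(\Gamma,\fb)\).
The second modification preserves the weight, because \(H^1_f(\Gamma,\fb/\fn)\) consists of unramified classes.
An infinitesimal conjugation then makes the two lifts agree on \(\Gamma\).
This proves the claim.

Let \(\mu_0\in X_*(T)\) be the weight of \(\rho_0\).
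By the implicit function theorem, for large \(n\) and every
\[
\mu\in\mu_0+(p-1)p^nX_*(T),
\]
there is \(\rho_\mu\in Y(E)\) of weight \(\mu\circ\eps\), and these points approach \(\rho_0\) uniformly as \(n\to\infty\).
They are odd, since the conjugacy class of an involution is locally constant.
Take \(\mu\) dominant, and such that its values on the roots and on \(0\) differ pairwise by at least two.
By Lemma~\ref{lem:gap}, applied to \(\fg\), the representation \(\rho_\mu\) has conductor one.
Its monodromy group \(M\) is connected by Lemma~\ref{lem:connected}.

Choose \(\gamma_1,\ldots,\gamma_t\in\mathcal G\) whose images under \(\rho_0\) generate a dense subgroup of the principal \(\PGL_2\).
Up to conjugacy, there are finitely many proper connected reductive subgroups \(L\subset G\) of maximal rank.
For each of them, the map \(L^t/\!/L\to G^t/\!/G\) is finite \cite{Vinberg}, and so has closed image.
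This image does not contain the point \((\rho_0(\gamma_i))_i\), because \(L\) has non-trivial center, whereas the principal \(\PGL_2\) has trivial centralizer.
For large \(n\), the same holds for \(\rho_\mu\).
Thus \(M\) lies in no proper parabolic subgroup and in no conjugate of any \(L\).
Consequently \(M\) is semisimple, and is either equal to \(G\) or of smaller rank.

There are finitely many conjugacy classes of connected semisimple subgroups of \(G\).
The cocharacters of \(T\) which are conjugate into one of smaller rank therefore lie in finitely many proper subspaces of \(X_*(T)\otimes\Q\).
Choose \(\mu\) outside these subspaces.
The Hodge--Tate cocharacter of \(\rho_\mu\) factors through \(M\) and is conjugate to \(\mu\), so \(M=G\).
There are infinitely many such \(\mu\), and they give non-conjugate representations.
\end{proof}

\section{Numerical data}\label{sec:data}

The field used in Sections~\ref{sec:residual}--\ref{sec:main} is \(k=\Q(\alpha)\), where \(\alpha\) is a root of
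\[
\phi(x)=x^7-x^6-15x^5+20x^4+33x^3-22x^2-32x-8.
\]
It is totally real of discriminant \(313^4\), and its Galois closure has the non-abelian group of order \(21\) as Galois group; see the tables of Jones and Roberts \cite{JR}.
We used one further property of \(k\).

\begin{lem}\label{lem:unit}
The element \(u=1-2/\alpha\) is a unit, and \(u^{24}\) has order \(13\) modulo \(\fp_1\).
\end{lem}

\begin{proof}
The element \(2/\alpha\) is a root of
\[
y^7+8y^6+11y^5-33y^4-40y^3+60y^2+8y-16.
\]
This polynomial is monic and takes the value \(-1\) at \(y=1\), so \(u\) is a unit.
We have
\[
\phi(x)\equiv(x-95)(x^2-73x-62)^3\pmod{313},
\]
and \(95\) is a simple root.
By Hensel's lemma it gives an embedding \(k\to\Q_{313}\), which defines the prime \(\fp_1\).
Modulo this prime,
\[
u\equiv113,\qquad u^4\equiv27,\qquad u^{12}\equiv-36,\qquad u^{24}\equiv44.
\]
Since \(\F_{313}^\times\) has order \(24\cdot13\), the assertion follows.
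\end{proof}

\end{document}
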